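\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{MainTheor}{Main Theorem}
\newtheorem*{IndexTheor}{The Chiral Index Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{lemma1}{Lemma 1}
\newtheorem*{lemma2}{Lemma 2}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Dif}{Dif}
\DeclareMathOperator{\Hoch}{Hoch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Wit}{Wit}
\DeclareMathOperator{\CT}{CT}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mb}{{\bullet}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
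\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}

\title{A Riemann--Roch--Hirzebruch theorem for vertex operators\\ and the chiral index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
We prove an analog of the Integral Conjecture of Feigin, Losev and Shoikhet in which differential operators are replaced by chiral differential operators, and Hochschild homology by the chiral homology of an elliptic curve. The supertrace of a vertex operator on the cohomology of a compact complex manifold becomes the integral of a class with coefficients in modular forms. In particular, Zhu's modular invariance holds for the chiral de Rham complex of every compact complex manifold.

The same method gives a chiral algebraic index theorem. A compact symplectic manifold with $p_1=0$ has a quantization by vertex algebras with a canonical trace, and the trace of the vacuum is the integral of $e^{\omega/2\pi i\hbar}$ against the Witten class. Both results rest on an explicit map from chiral chains to Hochschild chains, defined in all degrees.
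\end{abstract}

\section*{Introduction}
\subsection*{}
Let $X$ be a compact connected complex manifold of dimension $n$. A global holomorphic differential operator $D$ in a vector bundle acts on the cohomology of the bundle, and so has a supertrace. Feigin, Losev and Shoikhet [FLSh] attached to $D$ a class in $H^{2n}(X,\C)$ by computing a completed Hochschild homology. They extended the supertrace to Hochschild cycles by topological quantum mechanics, and conjectured that the resulting functional is the integral over $X$. This was proved by Engeli and Felder [EF] and Ramadoss [R]. The symplectic counterpart is the algebraic index theorem of Fedosov [Fe] and Nest and Tsygan [NT].

These theorems concern quantum mechanics on a circle. In [FLSh] the authors ask for other situations where their scheme produces an integral. Here we treat chiral field theory on an elliptic curve, that is, index theory on the loop space in the sense of Witten [W].

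The differential operators are replaced by a sheaf $\cV$ of chiral differential operators with $n$ even and $r$ odd coordinates. The vector bundle is replaced by a sheaf of Fock modules $\cP=\bigoplus_{w\ge0}\cP_w$. The definitions are in Section 3.1. The two main examples are:
\begin{itemize}
\item[1)] the chiral de Rham complex of an arbitrary $X$, with $r=n$;
\item[2)] purely even chiral differential operators on a spin manifold $X$, with $r=0$.
\end{itemize}
A global section $v$ of $\cV$ has a zero mode $v_0$, which acts on the finite-dimensional spaces $H^\mb(X,\cP_w)$. Put $q=e^{2\pi i\tau}$ and
\begin{equation}\label{Z}
Z(v)=q^{(r-n)/12}\sum_{w\ge0}q^w\str\bigl(v_0\,|\,H^\mb(X,\cP_w)\bigr).
\end{equation}
For $v=1$ this series is computed by the usual Riemann--Roch--Hirzebruch theorem (see [BL], [Ch]). For other $v$, conformal field theory predicts that it is modular. Zhu's theorem [Z] proves such statements for rational $C_2$-cofinite vertex algebras, but these hypotheses are not available here. We find a Riemann--Roch--Hirzebruch formula for $Z(v)$, and for the higher traces which involve the classes in $H^{>0}(X,\cV)$. Modularity follows from the formula.

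Let us describe the closest earlier work. Chiral homology is due to Beilinson and Drinfeld, whose computations for commutative algebras and chiral differential operators [BD, 4.6, 4.8] are the models for our local ones. Van Ekeren and Heluani [EH1], [EH2] related the chiral homology of an elliptic curve to Hochschild homology and to trace functions in degrees $0$ and $1$. Costello [Co] obtained the Witten genus as a volume in a field theory, and Gorbounov, Gwilliam and Williams [GGW] identified the observables of this theory with chiral differential operators. Gui and Li [GL] proposed a chiral algebraic index theory. They constructed a trace for free fields by Feynman integrals and found a formal Witten genus in Lie algebra cohomology. To our knowledge, the theorems below, on compact manifolds and with arbitrary insertions, are new. Our proofs use the two one-dimensional theorems quoted above, and do not use Feynman integrals.

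\subsection*{The main idea}
Let $R=\C[E_4,E_6]$ be the ring of modular forms for $SL_2(\Z)$. Every vertex algebra $V$ has a chiral chain complex $C_\mb(V)$ over $R$. Its $k$-chains are $k+1$ vectors of $V$ together with an elliptic function of $k+1$ points. We apply this to the Dolbeault algebra $V^\mb$ of $\cV$. As in [FLSh], the homology becomes computable after a completion (Theorem 3.3):

\begin{theorem*}
The completed chiral homology of $\cV$ in degree $k$ is canonically isomorphic to $H^{2n-k}(X,\C)\otimes R$.
\end{theorem*}

Thus a $0$-cycle $\xi$ of $C_\mb(V^\mb)$ has a class $[\xi]\in H^{2n}(X,\C)\otimes R$. On the other hand, topological quantum mechanics extends (\ref{Z}) to a functional $\Tr$ on all such cycles. Let $\eta=q^{1/24}\prod_{m\ge1}(1-q^m)$.

\begin{MainTheor}
For every $0$-cycle $\xi$ of $C_\mb(V^\mb)$,
\begin{equation}\label{main}
\Tr(\xi)=\eta^{2r-2n}\int_X[\xi].
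\end{equation}
\end{MainTheor}

\begin{corollary}
Let $v$ be a global section of $\cV$ of weight $h$. Then $Z(v)$ converges for $|q|<1$, $q\ne0$, and $\eta^{2n-2r}Z(v)$ is a holomorphic modular form of weight $h+n-r$ for $SL_2(\Z)$. For the chiral de Rham complex of any compact complex manifold, $Z(v)$ itself is a modular form of weight $h$.
\end{corollary}

Now let $(M,\omega)$ be a compact connected symplectic manifold of dimension $2n$. Its Witten class is
$$
\Wit(M)=\widehat A(M)\,\ch\bigotimes_{m\ge1}\Sym_{q^m}\bigl(T_\C M-\C^{2n}\bigr).
$$

\begin{IndexTheor}
Suppose that $p_1(M)=0$ in $H^4(M,\C)$. Then the functions on the arc space of $M$ admit a quantization by a sheaf of $\hbar$-adic vertex algebras. Its completed chiral homology in degree $k$ is $H^{2n-k}(M,\C)\otimes R((\hbar))$, and the class of the vacuum satisfies
$$
\int_M[1]=\int_M e^{\omega/2\pi i\hbar}\,\Wit(M).
$$
\end{IndexTheor}

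The two theorems have the same proof. We cut the elliptic curve along parallel circles, one through each point of a chain, and expand in Fourier modes. This turns a chiral chain into a series $\sum q^N\Phi_N$ of Hochschild chains, where $\Phi_N$ involves only the finitely many spaces $\cP_w$ with $w\le N$. We show that $\Phi=\sum q^N\Phi_N$ commutes with the differentials. Locally, both complexes have a single homology class, in degree $2n$. So $\Phi$ is multiplication by one power series, and a computation with free fields shows that this series is a power of $\eta$. The chiral side is defined over modular forms, and the Hochschild side is computed by the one-dimensional theorems.

\section{Chiral homology}
All vector spaces may be superspaces. We write formulas for even elements, and the Koszul sign rule applies to the others. Statements are referred to by the number of their subsection.

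\subsection{Elliptic functions}
Let $\wp$ and $\zeta$ be the Weierstrass functions of the lattice $2\pi i(\Z+\tau\Z)$. Denote by $F_k$ the $R$-algebra of functions of $z_0,\dots,z_k$ generated by
$$
\wp^{(m)}(z_i-z_j),\qquad \zeta_{ijl}=\zeta(z_i-z_j)+\zeta(z_j-z_l)+\zeta(z_l-z_i),
$$
with distinct indices $i,j,l$ and $m\ge0$. Thus $F_0=R$. The algebra $F_k$ is stable under permutations and under the derivatives $\partial_i$. Scaling the lattice together with the variables defines a grading by weight, in which $\wp^{(m)}$ has weight $m+2$ and $\zeta_{ijl}$ has weight $1$. The homogeneous components are finite-dimensional.

The Laurent coefficients of $f\in F_k$ at $z_k=z_j$ belong to $F_{k-1}$, as one sees on the generators.

\begin{lemma}
For $k\ge1$ the sequence
\begin{equation}\label{ML}
0\to F_{k-1}\to F_k\to\bigoplus_{j=0}^{k-1}t^{-1}F_{k-1}[t^{-1}]\to F_{k-1}\to0
\end{equation}
is exact. The middle map takes the polar parts at $z_k=z_j+t$, and the last one is the sum of the residues.
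\end{lemma}
\begin{proof}
An elliptic function of $z_k$ without poles equals its constant Laurent coefficient, and the residues of an elliptic function add up to zero. The poles of order at least two are realized by $\wp^{(m)}(z_k-z_j)$. Simple poles with residues of sum zero are realized by the $\zeta_{kj0}$.
\end{proof}

\subsection{The chiral chain complex}
Let $V$ be a vertex algebra, with translation $T$ and fields $Y(a,t)=\sum a_{(m)}t^{-m-1}$. We write an element of $V^{\otimes(k+1)}\otimes F_k$ as $[a_0|a_1,\dots,a_k;f]$, and regard $a_i$ as placed at $z_i$.

\begin{definition}
The space $C_k(V)$ is the quotient of $V^{\otimes(k+1)}\otimes F_k$ by the following relations:
\begin{itemize}
\item[(i)] antisymmetry in the pairs $(a_i,z_i)$, $1\le i\le k$;
\item[(ii)] $[\dots,Ta_i,\dots;f]+[\dots,a_i,\dots;\partial_if]=0$ for $i\ge1$;
\item[(iii)] a chain with $a_i=1$ for some $i\ge1$ is zero.
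\end{itemize}
The differential is
\begin{multline}\label{d}
d[a_0|a_1,\dots,a_k;f]=\sum_{j\ge1}(-1)^j\Res_{z_j=z_0}[Y(a_j,z_j-z_0)a_0|\dots\widehat{a_j}\dots;f]\\
+\sum_{1\le i<j}(-1)^{i+j}\Res_{z_i=z_j}[a_0|Y(a_i,z_i-z_j)a_j,\dots\widehat{a_i}\dots\widehat{a_j}\dots;f].
\end{multline}
The new vector is placed at $z_0$ in the first sum and at $z_j$ in the second.
\end{definition}

Without (iii), this is the Chevalley complex of the chiral bracket on the punctured elliptic curve, taken modulo total derivatives, with coefficients in $V$ (see [BD], [EH1]). The compatibility of $d$ with (i) and (ii), and the equation $d^2=0$, are the skew-symmetry and the Jacobi identity of this bracket. Relation (iii) is also preserved. Indeed, if $a_1=1$, the terms of (\ref{d}) which involve $a_1$ add up to the sum of all residues of $f$ in $z_1$, up to a common sign, and this sum is zero. By chiral homology we always mean the homology of this normalized complex. In degree $0$ it is Zhu's space of genus one coinvariants: the quotient of $V\otimes R$ by the elements $\Res_t f(t)Y(a,t)b$ with $f$ elliptic.

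We shall use two simple properties. First, if $V$ is graded by conformal weight, define the weight of a $k$-chain as the sum of the weights of the $a_i$ and of $f$, minus $k$. Then $d$ preserves weight. Second, the derivation $a_{(0)}$ acts by zero on homology. A homotopy is given by inserting $a$ at a new point on which $f$ does not depend.

\subsection{Free commutative algebras}
Let $G$ be a finite-dimensional space and $B=\Sym(G[T])$, with $Y(a,t)b=(e^{tT}a)b$. Let $K\subset C_\mb(B)$ be the $R$-span of the chains
\begin{equation}\label{K}
[a_0|u_1,\dots,u_k;1],\qquad a_0\in\Sym(G),\quad u_i\in G.
\end{equation}
The differential vanishes on $K$.

\begin{lemma}
We have $K=R\otimes\Sym(G)\otimes\Lambda(G)$, and the inclusion $K\subset C_\mb(B)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Both sides are polynomial functors of $G$. So it suffices to consider the part $C^l$ of $C_\mb(B)$ which is multilinear in $l$ even generators $u_1,\dots,u_l$. We have $C^0=R$. Define two chain maps from $C^{l-1}$ to $C^l$. The map $\mu$ multiplies $a_0$ by $u_l$. The map $\nu$, of degree one, places $u_l$ at a new point on which $f$ does not depend. The Lemma follows by induction if $\mu\oplus\nu$ is a quasi-isomorphism.

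Filter by the number $k$ of points other than $z_0$ that carry at least one of $u_1,\dots,u_{l-1}$. In the associated graded complex, the differential only moves $u_l$ from a point where it is alone to one of the other points. This complex is a direct sum over the ways to distribute $u_1,\dots,u_{l-1}$ among the points. Fix one such way, and order the $k$ points.

Let $Q=\C[T_1,\dots,T_{l-1}]$, where $T_i$ records the derivatives of $u_i$. If $u_l$ is alone, we remove its derivatives using (ii). If it is at $z_j$, we identify $T^mu_l/m!$ with $t^{-m-1}$. Up to sign, the differential then becomes the polar part map
$$
Q\otimes F_{k+1}\longrightarrow\bigoplus_{j=0}^kQ\otimes t^{-1}F_k[t^{-1}],
$$
taken modulo the images of $D_1,\dots,D_k$. Here $D_j$ is the sum of $\partial_j$ and the translations of the generators placed at $z_j$.

The $D_j$ are commuting endomorphisms of the exact sequence (\ref{ML}) for $F_{k+1}$, tensored with $Q$. Each of its four terms is a free $\C[D_1,\dots,D_k]$-module. To see this, choose an old generator $u_{i(j)}$ at each $z_j$ and use $D_j$ in place of $T_{i(j)}$. Hence the sequence stays exact modulo the $D_j$. So the kernel and the cokernel of the differential are both $(Q\otimes F_k)/(D_1,\dots,D_k)$. The map $\nu$ is an isomorphism onto the kernel, and $\mu$ onto the cokernel.
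\end{proof}

\section{From chiral chains to Hochschild chains}
\subsection{The general set-up}
We need modules whose fields live on the cylinder, with coordinate $x=e^z$. Write $\CT$ for the constant term.

\begin{definition}
A \emph{cylinder module} over $V$ is a graded space $P=\bigoplus_{w\ge0}P_w$ with fields $a(x)=\sum a_mx^{-m}$, linear in $a\in V$, where $a_mP_w\subset P_{w-m}$. We require $1(x)=\Id$, $(Ta)(x)=x\partial_xa(x)$, and
\begin{multline}\label{Bor}
\CT_{x_1}\Bigl(g(x_1/x_2)_{|x_1|>|x_2|}\,a(x_1)b(x_2)-g(x_1/x_2)_{|x_1|<|x_2|}\,b(x_2)a(x_1)\Bigr)\\
=\bigl(\Res_t g(e^t)Y(a,t)b\bigr)(x_2)
\end{multline}
for all $g\in\C[x^{\pm1},(1-x)^{-1}]$. The subscripts indicate the domain of expansion.
\end{definition}

This is a graded form of the $\phi$-coordinated modules of [HL]. If $V$ has a conformal vector, Zhu's change of variable [Z, \S4.2] makes every positive energy module into a cylinder module. The mode $a_0$ is then Zhu's operator $o(\phi a)$, where $\phi$ is the isomorphism from $V$ to its square bracket structure.

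Let $\cC$ be a linear category whose objects are the $P_w$, and whose morphisms are linear maps and include all the modes. Its normalized Hochschild complex $\Hoch_\mb(\cC)$ is spanned by the tensors
$$
A_0\otimes\dots\otimes A_k,\qquad A_i\colon P_{w_{i+1}}\to P_{w_i},\quad w_{k+1}=w_0,
$$
modulo those in which some $A_i$ with $i\ge1$ is an identity. The differential is $\sum(-1)^id_i$. Here $d_i$ composes $A_i$ with $A_{i+1}$ for $i<k$, and $d_k$ puts $A_kA_0$ in the first place.

\subsection{Construction of $\Phi$}
The Fourier expansions of $\wp(z)$, and of $\zeta(z)$ minus a multiple of $z$, have two properties. They are power series in $q$ with coefficients in $\C[x^{\pm1},(1-x)^{-1}]$. In the domain $|q|<|x|<1$ they are power series in $x$ and $q/x$. The multiple of $z$ cancels in $\zeta_{ijl}$. So every $f\in F_k$ is a power series in $q$ with coefficients in $\C[x_i^{\pm1},(x_i-x_j)^{-1}]$. Moreover, in the domain $|x_0|>\dots>|x_k|>|qx_0|$ it has an expansion
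$$
f=\sum_{m_i\ge0}f_{m_0,\dots,m_k}\,s_0^{m_0}\cdots s_k^{m_k},\qquad s_0=\frac{qx_0}{x_k},\quad s_i=\frac{x_i}{x_{i-1}}\ \ (i\ge1).
$$
Note that $q=s_0\cdots s_k$.

Let $\pi_w$ be the projection onto $P_w$. Using this expansion of $f$, set
\begin{equation}\label{Psi}
\Psi(a_0,\dots,a_k;f)=\CT_{x_0,\dots,x_k}\Bigl(f\sum_{w_0,\dots,w_k}q^{w_0}\bigotimes_{i=0}^k\pi_{w_i}a_i(x_i)\pi_{w_{i+1}}\Bigr).
\end{equation}
Let $A_i\colon P_{w_{i+1}}\to P_{w_i}$ be the corresponding mode of $a_i$. The summand in (\ref{Psi}) is $s_0^{w_0}\cdots s_k^{w_k}A_0\otimes\dots\otimes A_k$. Therefore
\begin{equation}\label{Psi2}
\Psi(a_0,\dots,a_k;f)=\sum_{N\ge0}q^N\sum_{0\le w_i\le N}f_{N-w_0,\dots,N-w_k}\,A_0\otimes\dots\otimes A_k.
\end{equation}
In particular, each coefficient of $q$ is a finite sum. Define
$$
\Phi[a_0|a_1,\dots,a_k;f]=\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\,\Psi(a_0,a_{\sigma(1)},\dots,a_{\sigma(k)};f).
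$$
Here and below, each vector keeps its own variable when the vectors are reordered, and $f$ is expanded in the domain given by the new order. We write $\Phi=\sum q^N\Phi_N$.

\subsection{The residue formula}
\begin{theorem*}
For every vertex algebra $V$ and every cylinder module $P$, the map
$$
\Phi\colon C_\mb(V)\to\Hoch_\mb(\cC)[[q]]
$$
is an $R$-linear map of complexes, where $R$ acts on the right-hand side by $q$-expansions. The component $\Phi_N$ involves only the objects $P_w$ with $w\le N$.
\end{theorem*}
\begin{proof}
The map $\Phi$ respects relation (i) by construction. It respects (ii) because the constant term of $x_i\partial_{x_i}$ of a series is zero. It respects (iii) because the modes of $1$ are identities or zero. The last assertion is clear from (\ref{Psi2}).

We next prove two identities. The first is cyclic invariance. The function $f$ does not change when $x_k$ is replaced by $x_k/q$. Passing from $(x_0,\dots,x_k)$ to $(x_k/q,x_0,\dots,x_{k-1})$ permutes the $s_i$ cyclically. So by (\ref{Psi2}), the cyclic shift of $\Psi(a_0,\dots,a_k;f)$ is $\Psi(a_k,a_0,\dots,a_{k-1};f)$. Hence
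\begin{equation}\label{cyc}
d_k\Psi(a_0,\dots,a_k;f)=d_0\Psi(a_k,a_0,\dots,a_{k-1};f).
\end{equation}

The second identity, for $0\le i<k$, is
\begin{multline}\label{res}
d_i\Psi(\dots,a_i,a_{i+1},\dots;f)-d_i\Psi(\dots,a_{i+1},a_i,\dots;f)\\
=\Res_{z_i=z_{i+1}}\Psi(\dots,Y(a_i,z_i-z_{i+1})a_{i+1},\dots;f).
\end{multline}
To prove it, fix all the objects except the one between the two operators, and fix a power of $q$ in $f$. Its coefficient is a rational function. Expand this function in the domain where $|x_i|$ and $|x_{i+1}|$ are comparable and the other variables are ordered as before. The coefficients of this expansion lie in $\C[x^{\pm1},(1-x)^{-1}]$, with $x=x_i/x_{i+1}$. Taking the constant term in the other variables selects one such coefficient $g$. The left-hand side of (\ref{res}) then becomes the left-hand side of (\ref{Bor}) for this $g$. The same is true of the right-hand sides, since these expansions commute with taking Laurent coefficients at $z_i=z_{i+1}$.

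Now apply the Hochschild differential to $\Phi[a_0|a_1,\dots,a_k;f]$. Pair the face $d_0$ of an ordering that begins with $a_j$ with the face $d_k$ of the ordering obtained by moving $a_j$ to the end. Their relative sign is $(-1)^k(-1)^{k-1}=-1$. By (\ref{cyc}) and (\ref{res}), these pairs give $\Phi$ of the first sum in (\ref{d}).

For $0<p<k$, pair the faces $d_p$ of two orderings that differ by exchanging the adjacent vectors $a_i,a_j$ in the places $p,p+1$, where $i<j$. Apart from the sign of the ordering of the remaining vectors, the coefficient is $(-1)^p(-1)^{i+j-1}=(-1)^{i+j}(-1)^{p-1}$. The factor $(-1)^{p-1}$ is the sign of moving the new vector from the first place to place $p$. By (\ref{res}), these pairs give $\Phi$ of the second sum in (\ref{d}).
\end{proof}

The Theorem holds with the same proof for dg vertex algebras and their total complexes.

\section{Applications to chiral differential operators}
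\subsection{The sheaves}
Let $\cV^{st}$ be the standard sheaf of vertex algebras on $\C^n$ from [MSV]. It is generated by the holomorphic functions of the coordinates $\gamma^i$, by even fields $\beta_i$ ($i\le n$), and by odd fields $c^\alpha,b_\alpha$ ($\alpha\le r$). The singular products of the generators are
$$
\beta_i(z)f(z')\sim\frac{\partial_if(z')}{z-z'},\qquad b_\alpha(z)c^\alpha(z')\sim\frac1{z-z'}.
$$
Functions and the $c^\alpha$ have weight $0$, while $\beta_i$ and $b_\alpha$ have weight $1$. Each weight component is a free $\cO$-module of finite rank on a basis of monomials. The operations $a_{(m)}b$ are given by Wick's formula, and are bidifferential operators in the coefficients.

The standard conformal vector makes $\cV^{st}$ into a cylinder module over itself:
$$
\cP^{st}=\cO\otimes\Lambda[c_0]\otimes\Sym(\gamma_{-m},\beta_{-m},b_{-m},c_{-m}:m>0).
$$
Here $\gamma_0^i$ acts as multiplication by the coordinate, $\beta_{i,0}$ as $\partial_i$, and $b_{\alpha,0}$ as $\partial/\partial c_0^\alpha$.

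\emph{We assume that $\cV$ is a sheaf of graded vertex algebras on $X$ and that $\cP$ is a sheaf of cylinder modules over it, with the following properties.} The pair $(\cV,\cP)$ is identified with $(\cV^{st},\cP^{st})$ on the charts of a holomorphic atlas. The transition maps are differential operators on each graded component. On $\cP_w$ they are block triangular, with $\cO$-linear diagonal blocks.

Thus $\cP_w$ need not be an $\cO$-module, but it has a finite filtration whose quotients are vector bundles. In particular its cohomology is finite-dimensional.

\subsubsection{The chiral de Rham complex}
The transition maps of the chiral de Rham complex preserve the standard conformal vector on every complex manifold, and they are triangular in the above sense [MSV]. So the assumptions hold with $r=n$ and $\cP=\cV$.

\subsubsection{The even case}
Let $\cV$ be a sheaf of chiral differential operators with $r=0$. By [GMS], such a sheaf exists when $\ch_2(T_X)$ vanishes in $H^2(X,\Omega^2_{cl})$. If $X$ is K\"ahler, this is equivalent to its vanishing in $H^4(X,\C)$. The following construction is close to those in [ACM].

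\begin{lemma}
A square root $K_X^{1/2}$ of the canonical bundle determines a sheaf $\cP$ which satisfies our assumptions. The associated graded bundle of $\sum q^w\cP_w$ is $K_X^{1/2}\otimes\bigotimes_{m\ge1}\Sym_{q^m}(T_X\oplus T_X^*)$.
\end{lemma}
\begin{proof}
The degree zero part of $\beta_i(xe^t)f(x)$ on $\cP_0^{st}$ is $\partial_i\circ f+(\partial_if)/(e^t-1)$. Its constant Laurent coefficient is the zero mode of $\beta_{i(-1)}f$, which is therefore $f\partial_i+\frac12\partial_if$. The zero mode of $f\,T\gamma^i$ vanishes on $\cP_0^{st}$. So an element of $\cV_1$ acts on $\cP_0^{st}$ as the Lie derivative of half-densities along the underlying vector field. This description is independent of the chart.

Let $P$ and $P'$ be the standard modules of two charts. Identify $P_0$ and $P_0'$ with $K_X^{1/2}$. Extend this identification to a map $j\colon P\to P'$ that commutes with the creation modes $\gamma_{-m},\beta_{-m}$ of the first chart. By the commutation relations, $j$ commutes with all modes of $\gamma$ and $\beta$. In both modules the modes of a function $f$ satisfy
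$$
[\gamma^i_l,f_m]=0,\qquad[\beta_{i,l},f_m]=(\partial_if)_{l+m},\qquad
m f_{-m}u=\sum_i\sum_{l=1}^m l\,\gamma^i_{-l}(\partial_if)_{l-m}u,
$$
where in the last formula $u$ has degree $0$ and $m>0$. This last formula comes from $Tf=\sum\partial_if\cdot T\gamma^i$. These relations determine the modes of functions from their action in degree $0$, so $j$ commutes with them as well. Functions and the $\beta_i$ generate $\cV$, so by (\ref{Bor}) $j$ is a map of modules. Both modules are generated in degree $0$. Hence the maps $j$ are invertible and satisfy the cocycle condition.

By construction they are differential operators. Under a change of chart, $\gamma$ becomes a function of $\gamma'$, and $\beta$ becomes a combination of the $\beta'_{(-1)}f$ plus a $1$-form. So a creation mode is transformed by the Jacobian matrix, up to terms which produce fewer factors $\beta$, or the same number of factors $\beta$ and more factors $\gamma$. This gives the triangularity and the associated graded bundle.
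\end{proof}

\subsection{The trace before the completion}
Holomorphic differential operators act on smooth $(0,\mb)$-forms and commute with $\bar\partial$. So $\cV$ and $\cP_w$ have Dolbeault resolutions, and $V^\mb=\bigoplus_h\Gamma(X,\cV_h^{0,\mb})$ is a dg vertex algebra (compare [Ch]). Its modes belong to the dg category $\cC^\mb$ with objects $\cP_w$, whose morphisms are the Dolbeault complexes of the sheaves of holomorphic differential operators between them.

We recall the two functionals of [FLSh] on $HH_0(\cC^\mb)$. Both are compatible with enlarging the set of objects, so we may add vector bundles and the terms of the filtrations of the $\cP_w$.

The first functional, $\Upsilon$, is given by topological quantum mechanics. One transfers the action on the Dolbeault complexes to an $A_\infty$-action on their cohomology and takes the supertrace. Equivalently, $\Upsilon$ is induced by the dg functor $\cP_w\mapsto\Gamma(X,\cP_w^{0,\mb})$ to complexes with finite-dimensional cohomology. On a holomorphic endomorphism it is the usual supertrace.

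For the second, let $\widehat\Hoch_\mb$ be the complex of sheaves obtained from the Hochschild chains of differential operators by taking jets along the diagonal. Locally every object is a sum of even and odd copies of $\cO$. So the matrix supertrace identifies its homology with that for the single object $\cO$. This homology is the constant sheaf $\C$ in degree $2n$. In any coordinates it is generated by
$$
\theta_0=1\otimes\operatorname{Alt}(\gamma^1\otimes\partial_1\otimes\dots\otimes\gamma^n\otimes\partial_n),
$$
where $\operatorname{Alt}$ is the signed sum over all permutations (see [Br], [FLSh, 3.2], [EF]). Taking holomorphic jets of Dolbeault chains thus gives a map $\vartheta\colon HH_0(\cC^\mb)\to H^{2n}(X,\C)$.

The Integral Conjecture, proved in [R] (and in [EF] for holomorphic operators), says:
\begin{equation}\label{IC}
\Upsilon=\int_X\circ\,\vartheta\quad\text{on } HH_0(\Dif^\mb(\cE))\text{ for every holomorphic vector bundle }\cE.
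\end{equation}
Here $\Dif^\mb(\cE)$ is the Dolbeault algebra of differential operators in $\cE$. We include in $\int_X$ the constant, depending only on $n$, which comes from the normalization of $\theta_0$. In [R] germs are used in place of jets. Passing to jets preserves $\theta_0$, so this does not change $\vartheta$.

\begin{lemma}
The equality $\Upsilon=\int_X\circ\,\vartheta$ holds on $HH_0(\cC^\mb)$.
\end{lemma}
\begin{proof}
A cycle involves finitely many $\cP_w$. Let $0\to F'\to F\to\cE'\to0$ be a step of the filtration of one of them. It has local splittings $s_\alpha$ by differential operators. If $\rho_\alpha$ is a partition of unity, $s=\sum s_\alpha\circ\rho_\alpha$ is a global splitting with smooth coefficients. So $F$ is the extension of $\cE'$ by $F'$ defined by the closed morphism $\bar\partial s$ of degree one.

Let $\cE$ be the direct sum of all the quotients that occur, with their parity forgotten. Then the given $\cP_w$ are obtained from $\cE$ by taking summands, changing parity and forming extensions. These operations do not change Hochschild homology [Ke]. Hence the cycle is homologous to a cycle of $\Dif^\mb(\cE)$, and (\ref{IC}) applies.
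\end{proof}

For a $0$-cycle $\xi$ of the total complex $C_\mb(V^\mb)$, we define
\begin{equation}\label{Tr}
\Tr(\xi)=q^{(r-n)/12}\sum_{N\ge0}q^N\,\Upsilon(\Phi_N\xi).
\end{equation}
By Theorem 2.3 it vanishes on boundaries. For a holomorphic section $v$ we have $\Phi(v)=\sum q^w\,v_0|_{\cP_w}$, so $\Tr(v)=Z(v)$.

\subsection{The completed chiral complex}
In Definition 1.2, replace the tensor product of the weight components of $\cV$ by the formal completion of their external product along the diagonal of $X^{k+1}$. Differential operators act on such completions, so we obtain a complex of sheaves $\widehat C_\mb(\cV)$ on $X$. It is a direct sum over the weights. The \emph{completed chiral homology} in degree $k$ is $\mathbb H^{-k}(X,\widehat C_\mb(\cV))$. It is computed by the Dolbeault resolution, and taking holomorphic jets maps $C_\mb(V^\mb)$ to the global sections of this resolution.

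In a chart, consider the chain
$$
\theta=[\,b_1c^1\cdots b_rc^r\,|\,\gamma^1,\beta_1,\dots,\gamma^n,\beta_n;1\,].
$$
It has degree $2n$ and weight $r-n$.

\begin{lemma1}
On a polydisc in a chart, the homology of $\widehat C_\mb(\cV)$ is the free $R$-module generated by $\theta$.
\end{lemma1}
\begin{proof}
Let $G$ be the span of $\gamma,\beta,b,c$. Let $\mathcal K$ be the span of the chains (\ref{K}), where now $a_0\in\cO[\beta,b,c]$. The products $u_{(0)}u'$ of two generators are scalars, so by (iii) the second sum in (\ref{d}) vanishes on $\mathcal K$. In the first sum, $u_{(0)}$ acts on $a_0$ as the derivative with respect to the generator conjugate to $u$, up to sign. So $\mathcal K$ is a subcomplex, namely a Koszul complex as in [Br].

The even generators contribute the de Rham complex of the product of the polydisc with $\C^n$, polynomial in $\beta$, with the $j$-forms placed in degree $2n-j$. Its homology is spanned by the $0$-form $1$. An odd generator $u$ contributes a complex $\Lambda[u]\otimes\C[\sigma]$ with differential $\partial_u\partial_\sigma$, where $\sigma$ is the conjugate generator placed at a point other than $z_0$. Its homology is spanned by $u\otimes1$. Hence $H_\mb(\mathcal K)=R\theta$.

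It remains to show that $\mathcal K\subset\widehat C_\mb(\cV)$ is a quasi-isomorphism. Fix the weight $h$ and filter by the total number of factors $\beta$ and $b$, with their derivatives. The filtration is finite in each degree. Every Wick contraction lowers it, so the associated graded differential is that of the commutative algebra $B=\Sym(G[T])$.

Let $\gamma^{(j)}$ be the coordinates in the $j$-th factor. Use $\gamma^{(0)}$ and the differences $\gamma^{(j)}-\gamma^{(0)}$ as variables. The relations and the commutative differential do not involve $\gamma^{(0)}$ explicitly. Thus $C_\mb(B)=\C[\gamma^{(0)}]\otimes C'$ and $K=\C[\gamma^{(0)}]\otimes K'$, and $K'\to C'$ is a quasi-isomorphism by Lemma 1.3. Both complexes are graded by the weight $h$ and by the polynomial degree $e$ in the remaining variables. The components $C'_{k,h,e}$ are finite-dimensional. In weight $h$, the associated graded of our inclusion is
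$$
\prod_e\cO\otimes K'_{\mb,h,e}\longrightarrow\prod_e\cO\otimes C'_{\mb,h,e},
$$
which is therefore a quasi-isomorphism.
\end{proof}

The modes depend on a section of $\cV$ through differential operators. So each $\Phi_N$ extends to a map of complexes of sheaves $\widehat C_\mb(\cV)\to\widehat\Hoch_\mb$.

\begin{lemma2}
On homology, $\Phi(\theta)=\prod_{m\ge1}(1-q^m)^{2r-2n}\cdot\theta_0$.
\end{lemma2}
\begin{proof}
Here $f=1$, so only the terms with $w_0=\dots=w_k=N$ occur in (\ref{Psi2}), and only zero modes appear. Write $\cP_w^{st}=\cO\otimes S_w$. The zero modes of $\gamma^i$ and $\beta_i$ act only on $\cO$. The zero mode $A$ of $b_1c^1\cdots b_rc^r$ acts only on $S_w$. So the matrix supertrace of $\Phi(\theta)$ is $\sum q^w\str(A|S_w)\cdot\theta_0$.

The space $\bigoplus S_w$ is a tensor product of Fock spaces, and the sum factorizes. Each pair $\beta_i,\gamma^i$ contributes $\prod(1-q^m)^{-2}$. For a pair $b,c$, the zero mode of $bc$ is $b_0c_0$ plus an operator acting only on the nonzero modes. On $\Lambda[c_0]$ we have $\str(1)=0$ and $\str(b_0c_0)=1$. So this pair contributes $\prod(1-q^m)^2$.
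\end{proof}

\begin{theorem*}
The complex $\widehat C_\mb(\cV)$ has a single homology sheaf, in degree $2n$. It is the constant sheaf $R$, and the class of $\theta$ does not depend on the chart. Hence
$$
\mathbb H^{-k}(X,\widehat C_\mb(\cV))=H^{2n-k}(X,\C)\otimes R.
$$
\end{theorem*}
\begin{proof}
By Lemma 1, the classes of $\theta$ in two charts differ locally by an element of $R$ of weight zero, that is, by a constant. By Lemma 2, $\Phi_0$ sends both of them to $\theta_0$. So the constant is $1$.
\end{proof}

We denote by $[\xi]\in H^{2n}(X,\C)\otimes R$ the image of a $0$-cycle $\xi$ of $C_\mb(V^\mb)$.

\subsection{The integral theorem}
\begin{proof}[Proof of the Main Theorem]
The complexes $\widehat C_\mb(\cV)$ and $\widehat\Hoch_\mb$ each have one homology sheaf, in the same degree. So the map induced by $\Phi_N$ on hypercohomology is determined by its action on this sheaf. By Lemma 2 of Section 3.3 and $R$-linearity, it sends $f\in R$ to the coefficient of $q^N$ in $f\prod(1-q^m)^{2r-2n}$. Since $\Phi_N$ commutes with taking jets,
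$$
\sum_Nq^N\,\vartheta(\Phi_N\xi)=\prod_{m\ge1}(1-q^m)^{2r-2n}\cdot[\xi].
$$
Integrate over $X$, apply Lemma 3.2, and multiply by $q^{(r-n)/12}$. By (\ref{Tr}), the result is (\ref{main}).
\end{proof}

\begin{proof}[Proof of the Corollary]
The cycle $v$ has weight $h$, and $\theta$ has weight $r-n$. So $\int_X[v]$ is an element of $R$ of weight $h+n-r$, and $Z(v)=\eta^{2r-2n}\int_X[v]$.
\end{proof}

\begin{remark}
For the chiral de Rham complex, $Z(v)=0$ when $h$ is odd or equal to $2$. For $h<12$ the whole series is determined by its constant term, which is the supertrace of one differential operator on the Hodge cohomology of $X$. In the even case, Lemma 3.1.2 and the Riemann--Roch--Hirzebruch theorem show that $\int_X[1]$ is the Witten genus. Its modularity is thus a consequence of the existence of $\cV$.
\end{remark}

\section{The case of a symplectic manifold}
\subsection{Chiral quantization}
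Let $y^1,\dots,y^{2n}$ be linear coordinates on a symplectic vector space, with Poisson tensor $\omega^{ij}$. The algebra of functions on formal arcs is
$$
J=\C[[y]][Ty,T^2y,\dots]=\bigoplus_{m\ge0}J_m,
$$
where $T^jy$ has weight $j$. Put $W=J[[\hbar]]$, with $\hbar$ of weight $-1$. Wick's formula for the contraction $y^i(z)y^j(z')\sim\hbar\omega^{ij}/(z-z')$ makes $W$ a vertex algebra modulo each power of $\hbar$. The constructions of Sections 1 and 2 are applied modulo these powers.

The bracket $[a,b]=a_{(0)}b$ defines a Lie algebra
$$
\g=\prod_{m\ge0}\g_m,\qquad\g_m=\hbar^{m-1}J_m/TJ_{m-1},
$$
which acts on $W$ by weight-preserving derivations. The terms with $l$ contractions in $[\g_m,\g_{m'}]$ lie in $\g_{m+m'+l-1}$. In the leading order, $\g_0$ is the Poisson algebra of formal functions, and it acts on $\g_m$ by Hamiltonian vector fields. The quadratic elements of $\g_0$ form the subalgebra $\mathfrak{sp}_{2n}$ of $\g$, with its linear action.

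Let $(M,\omega)$ be as in the Introduction. We use the bundles associated with its symplectic frame bundle. Fedosov's construction [Fe], applied to the Poisson algebra $\g_0$, gives a connection
$$
\nabla_0=-\delta+(\text{a symplectic connection})+(\text{terms of degree}\ge3\text{ in }y).
$$
Here $\delta=\sum dx^i\,\partial/\partial y^i$, where the $dx^i$ form the coframe. The curvature of $\nabla_0$ is the central form $\omega/\hbar$, up to a sign fixed by the conventions. A \emph{chiral Fedosov connection} is a lift of $\nabla_0$ to a $\g$-valued connection $\nabla$ with the same curvature. This equation is considered in [SL]. The flat sections of $W$ then form a sheaf of $\hbar$-adic vertex algebras. By Fedosov's iteration it is a deformation of the sheaf of flat sections of $J$, that is, of the functions on the arc space of $M$.

\begin{theorem*}
If $p_1(M)=0$ in $H^4(M,\C)$, a chiral Fedosov connection exists.
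\end{theorem*}
\begin{proof}
Suppose the curvature has the required form modulo $\prod_{j\ge m}\g_j$. By the Bianchi identity its component in $\g_m$ is a $2$-cocycle of $(\Omega^\mb(M,\g_m),\nabla_0)$. If this cocycle is exact, we remove it by correcting the connection by a $\g_m$-valued form.

The complex $\Omega^\mb(M,J_m)$ has no cohomology in positive degrees, because its leading differential is $-\delta$. For $m\ge2$ the sequence $0\to J_{m-1}\to J_m\to\g_m\to0$ is exact, so there is no obstruction. For $m=1$ we have the exact sequence
\begin{equation}\label{four}
0\to\C\to J_0\xrightarrow{T}J_1\to\g_1\to0.
\end{equation}
Its connecting maps identify the space of obstructions with $H^4(M,\C)$.

The obstruction comes from the double contraction of $f,g\in J_0$. This is a constant multiple of
$$
\omega^{ik}\omega^{jl}\,T(\partial_i\partial_jf)\,\partial_k\partial_lg
=\pm\operatorname{tr}\bigl(T(\partial\xi_f)\,\partial\xi_g\bigr)\in J_1/TJ_0,
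$$
where $\partial\xi_f$ is the Jacobian matrix of the Hamiltonian field of $f$. The right-hand side is the well-known $2$-cocycle defined on the Lie algebra $\mathfrak{vect}_{2n}$ of all formal vector fields [MSV]. It is $GL_{2n}$-invariant and vanishes when one argument is linear. The connecting maps of (\ref{four}) send it to a class in $H^4(\mathfrak{vect}_{2n},O(2n))$, and the obstruction is the corresponding characteristic class of $M$. This cohomology group is spanned by $p_1$ [Fu]. So the obstruction vanishes.
\end{proof}

\subsection{The completed chiral homology}
Fix a chiral Fedosov connection. Let $\widehat C_\mb(W)$ be the chiral complex over $\C[[\hbar]]$, with tensor products completed in $y$ and $\hbar$, and then with $\hbar$ inverted. The completed chiral homology of the quantization is, by definition, the homology of the total complex $\Omega^\mb(M,\widehat C_\mb(W))$. Put
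$$
\theta=\hbar^{-n}[\,1\,|\,y^1,\dots,y^{2n};1\,].
$$

\begin{theorem*}
The homology of $\widehat C_\mb(W)$ is $R((\hbar))\theta$. The completed chiral homology in degree $k$ is $H^{2n-k}(M,\C)\otimes R((\hbar))$.
\end{theorem*}
\begin{proof}
Before inverting $\hbar$, the chains (\ref{K}) with $a_0\in\C[[y]][[\hbar]]$ form a subcomplex. Modulo $\hbar$, and in each weight, its inclusion is the product over all polynomial degrees of the quasi-isomorphisms of Lemma 1.3. Both complexes are $\hbar$-complete and torsion-free, so the inclusion is a quasi-isomorphism. The subcomplex is the formal de Rham complex with its differential multiplied by $\hbar$, and with $j$-forms in degree $2n-j$. This proves the first assertion.

All these identifications are equivariant for the structure group, and the homogeneous components are finite-dimensional. So they hold for smooth forms with values in the associated bundles. The class $\theta$ is invariant, and $\g$ acts by zero on homology (Section 1.2). Filter the total complex by the degree of forms. The first page is the de Rham complex $\Omega^\mb(M,R((\hbar)))\theta$, which gives the second assertion.
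\end{proof}

A flat section $v$ of $W$ thus has a class $[v]\in H^{2n}(M,\C)\otimes R((\hbar))$. The functional $v\mapsto\int_M[v]$ vanishes on $\Res_tf(t)Y(a,t)b$ for flat $a,b$ and elliptic $f$. This is the canonical trace of the quantization.

\subsection{The index theorem}
Let $A=\C[[y]][[\hbar]]$ be the Weyl algebra with the Moyal product. Put
$$
P=\bigoplus_{w\ge0} S_w\otimes A,\qquad\bigoplus_wS_w=\C[y^i_{-m}:m>0].
$$
It is a cylinder module over $W$ with $[y^i_m,y^j_l]=\hbar\omega^{ij}\delta_{m+l,0}$, where $y^i_0$ acts by left multiplication on $A$. For polynomial elements this is the standard module of Section 3.1, with $\cO$ replaced by $A$. The action extends to $W$ by continuity.

All modes commute with right multiplication by $A$. So $a_0$ acts on $P_0=A$ as left multiplication by an element $o(a)$, and $o(f)=f$ for $f\in J_0$. By (\ref{Bor}) with $g=1$,
\begin{equation}\label{inner}
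[a_0,b(x)]=(a_{(0)}b)(x).
\end{equation}
Hence $a\mapsto a_0$ and $a\mapsto o(a)$ are Lie algebra homomorphisms on $\g$. Applying $o$ to $\nabla$ gives an ordinary Fedosov connection on $A$ with the same central curvature. Let $\cA$ be its algebra of flat sections, a deformation quantization of $M$.

Let $\g$ act on $P_w$ by $p\mapsto a_0p-p\,o(a)$. This action has no pole in $\hbar$, kills the center, and is the linear action on $\mathfrak{sp}_{2n}$. So $\nabla$ induces a flat connection on $P_w$, compatible with the connections on $W$ and $A$. Give all $y^i_m$ degree $1$ and $\hbar$ degree $2$. Then this connection is $-\delta$ plus terms of non-negative degree. By Fedosov's iteration, the value at $y_0=0$ identifies its space $\cP_w$ of flat sections with $\Gamma(M,S_w)[[\hbar]]$. Therefore $\cP_w$ is a finitely generated projective right $\cA$-module which deforms the vector bundle $S_w$. The bundle $P_w$ is recovered from it by extension of scalars.

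We recall the algebraic index theorem ([Fe], [NT]; see also [FFSh]). The completed Hochschild homology of $A[\hbar^{-1}]$ has one generator, $\theta_0=\hbar^{-n}\,1\otimes\operatorname{Alt}(y^1\otimes\dots\otimes y^{2n})$. So, as in Theorem 4.2, an endomorphism of a finitely generated projective $\cA$-module $\mathcal Q$ has a class in $H^{2n}(M,\C)((\hbar))$. The integral of this class is the canonical trace $\Tr_\cA$ of the endomorphism. The theorem states that
\begin{equation}\label{AIT}
\Tr_\cA(\Id_{\mathcal Q})=\int_M\ch(\mathcal Q/\hbar\mathcal Q)\,\widehat A(M)\,e^{\omega/2\pi i\hbar}.
\end{equation}
We fix the sign of the Poisson tensor, and a common constant factor in $\theta_0$ and $\theta$, so that it takes this form.

\begin{theorem*}
For every flat section $v$ of $W$,
\begin{equation}\label{symp}
\sum_{w\ge0}q^w\Tr_\cA(v_0\,|\,\cP_w)=\prod_{m\ge1}(1-q^m)^{-2n}\int_M[v].
\end{equation}
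In particular, $\int_M[1]=\int_Me^{\omega/2\pi i\hbar}\Wit(M)$.
\end{theorem*}
\begin{proof}
Let $\cC$ be the category of the free right $A$-modules $P_w$, with $\hbar$ inverted. The maps $\Phi_N$ are continuous, and they commute with the connections by (\ref{inner}). So they map $\Omega^\mb(M,\widehat C_\mb(W))$ to the forms with values in the completed Hochschild complex of $\cC$. The fibre homology of the latter is generated by $\theta_0$, since $P_0=A$ and the other objects are free.

As in Lemma 2 of Section 3.3, only the zero modes $y^i_0$ occur in $\Phi(\theta)$. Thus on the fibre homology
$$
\Phi(\theta)=\sum_wq^w\dim S_w\cdot\theta_0=\prod_{m\ge1}(1-q^m)^{-2n}\,\theta_0 .
$$
Filtering by the degree of forms, we see that $\Phi$ acts on the total homology as multiplication by this series. Applying it to $v$ and integrating gives (\ref{symp}).

Take $v=1$. We have $\sum q^wS_w\cong\bigotimes_m\Sym_{q^m}(T_\C M)$, so (\ref{AIT}) and (\ref{symp}) give
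$$
\int_M[1]=\prod_{m\ge1}(1-q^m)^{2n}\int_Me^{\omega/2\pi i\hbar}\,\widehat A(M)\,\ch\bigotimes_{m\ge1}\Sym_{q^m}(T_\C M).
$$
The right-hand side is $\int_Me^{\omega/2\pi i\hbar}\Wit(M)$.
\end{proof}

Together with Theorems 4.1 and 4.2, this proves the Chiral Index Theorem. Since $\theta$ has weight $-n$, we also get the analog of the Corollary: if $v$ has weight $h$, the coefficient of $\hbar^j$ in $\int_M[v]$ is a modular form of weight $h+n+j$.

\section{Open questions}
The chains $\Psi$ are cyclically invariant, so one can try to carry out the whole construction with cyclic homology, as in the last section of [FLSh]. The class of the vacuum should then have components in all even degrees. We expect it to be the full Witten class, but we have only computed the top component.

The chiral complex makes sense on a curve of any genus, whereas $\Phi$ uses Fourier expansion on an elliptic curve. Is there a map of this kind for every decomposition of a curve into pairs of pants? It would give Riemann--Roch--Hirzebruch formulas for correlation functions in all genera.

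\end{document}
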